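# Dense point spectrum for the skew-shift Schrödinger operator at every coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Schrödinger operator with potential $2\lambda\cos 2\pi(x+ny+n^2\omega/2)$ is conjectured to have positive Lyapunov exponent, Anderson localization and no spectral gaps, for every $\lambda\ne0$. We prove these statements off a nowhere dense subset of the spectrum. For every $\lambda\neq0$ and every Diophantine $\omega$, the spectrum is the closure of an open set on which the Lyapunov exponent is positive and, for almost every phase, Anderson localization holds. In particular, the eigenvalues are dense in the spectrum. The cosine may be replaced by any nonconstant trigonometric polynomial.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$, let $\omega$ be irrational, and let $v$ be a nonconstant real trigonometric polynomial on $\mathbb T$. For $p=(x,y)\in\mathbb T^2$ consider on $\ell^2(\mathbb Z)$ the operator
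$$(H_p\psi)_n=\psi_{n+1}+\psi_{n-1}+V_n\psi_n,\qquad V_n=v(x+ny+n^2\omega/2).$$
The main example is $v(x)=2\lambda\cos2\pi x$. The potential is generated by
$$T(x,y)=(x+y+\omega/2,\ y+\omega),$$
which is the standard skew-shift after a translation of $y$. The spectrum $\Sigma$ does not depend on $p$. Put
$$A(z,p)=\begin{pmatrix}z-v(x)&-1\\1&0\end{pmatrix},\qquad M_n(z,p)=A(z,T^{n-1}p)\cdots A(z,p).$$
The Lyapunov exponent is $L(z)=\lim_n\frac1n\int\log\|M_n(z,p)\|\,dp$.

Boshernitzan and Damanik [BD1, BD2] showed that, for almost every $\omega$, a generic *continuous* sampling function on $\mathbb T^2$ produces no eigenvalues for almost every phase. As they note, skew-shift operators had been expected to have plenty of eigenvalues. For the cosine, the conjecture is that at every nonzero coupling $L>0$ everywhere, Anderson localization holds, and $\Sigma$ has no gaps; see [B3, Chapter 15] and [HLS2]. Here *Anderson localization* means pure point spectrum with exponentially decaying eigenfunctions.

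### Previous results

Herman's bound [H] gives $L\ge\log|\lambda|$. At large coupling, Bourgain, Goldstein and Schlag [BGS] proved localization outside a small set of parameters, and Krüger [K1] proved that $\Sigma$ contains intervals; see also [T]. Chan, Goldstein and Schlag [CGS] obtained a localization statement from the assumption $L>0$, allowing an exceptional set of energies.

At small coupling, the strongest results are due to Bourgain, and in both of them the frequency depends on $\lambda$.

- In [B1], $L>0$ for most energies when $\lambda$ is small and $\omega$ is sufficiently small.
- In [B2], for each $\lambda\ne0$ and a positive measure set of frequencies, the operator at a particular phase has some point spectrum, whose closure has positive measure.

Han, Lemm and Schlag [HLS1, HLS2] gave finite-size criteria and perturbative evidence for positivity. Krüger [K2, K3] treated high-dimensional and modified models. Shi and Wen [SW] recently proved localization at all couplings for the unbounded potential $\tan\pi(\theta+n^2\alpha)$, using the special structure of the tangent.

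To my knowledge, for the cosine with a given frequency, such as the golden mean, and arbitrarily small coupling, it was not known whether there is any point spectrum, or whether $\Sigma$ contains an interval.

### Results

Call $\omega$ *Diophantine* if $\|k\omega\|\ge c|k|^{-C}$ for some $c,C>0$ and all integers $k\neq0$. We write $|\cdot|$ for Lebesgue measure. No assumption is made on the size of $v$.

**Theorem 1.** *Let $\omega$ be Diophantine.*

1. *$L$ is continuous on $\mathbb R$.*
2. *The open set $\mathcal O=\operatorname{int}\Sigma\cap\{L>0\}$ is dense in $\Sigma$, and $|\mathcal O|\ge\max v-\min v$.*
3. *For every $x$ and almost every $y$, the operator $H_{(x,y)}$ has Anderson localization in $\{L>0\}$.*

*Consequently, for these phases the eigenvalues are dense in $\Sigma$. For $v=2\lambda\cos2\pi x$ with $|\lambda|>1$, localization holds on the whole spectrum.*

**Theorem 2.** *Let $\omega$ be any irrational number. Then $\Sigma\cap\{L>0\}$ has measure at least $\max v-\min v$, and it has positive measure in every open interval that meets $\Sigma$.*

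These theorems do not settle the full conjecture. I do not exclude gaps. For $|\lambda|\le1$, I also do not exclude continuous spectrum carried by the closed set $\{L=0\}$, which is nowhere dense in $\Sigma$.

### Method

The potentials with $y=0$ are even in $n$ for *every* $x$. Along this circle, the argument of the Green function can vary only at energies in $\Sigma\cap\{L>0\}$. If it does not vary on some interval meeting $\Sigma$, the growth of quadratic Weyl sums forces the operator to be reflectionless on a subinterval (§4). We rule this out by complexifying $y$ (§3). In §5 we prove a large deviation theorem that assumes only $L>0$. It gives localization (§6) and intervals in the spectrum (§7).

Several ideas have precedents. Reflection symmetry underlies Thouless's bandwidth bound for the almost Mathieu operator [Th]. Contradicting the analytic continuation supplied by Kotani theory is a strategy of [AJ]. Complexifying $x$ goes back to [H]. Section 6 follows the scheme of [BG, BGS, B3].

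## 2. Preliminaries

Write $e(t)=e^{2\pi it}$. The letters $c,C$ denote positive constants that may change from line to line. Standard facts about ergodic Schrödinger operators can be found in [DF]. The map $T$ is minimal and uniquely ergodic, $\Sigma$ has no isolated points, and $L$ is nonnegative and upper semicontinuous.

For $z\notin\mathbb R$, let $\psi^\pm$ be solutions of $H_p\psi=z\psi$ that are square summable at $\pm\infty$, and put $r^\pm(z,p)=\psi^\pm_0/\psi^\pm_{-1}$. These functions are holomorphic in $z$ and continuous in $p$. They solve the Riccati equation
$$r\circ T=z-v(x)-1/r.\tag{2.1}$$
Moreover,
$$\mp\frac{\operatorname{Im}r^\pm}{\operatorname{Im}z}>0,\qquad \int\log|r^\pm|\,dp=\mp L(z).\tag{2.2}$$
We have $r^+=-\langle\delta_0,(H^+_p-z)^{-1}\delta_0\rangle$, where $H_p^+$ is the restriction to $[0,\infty)$. For bounded $z$, the Combes–Thomas estimate and differentiation of the resolvent give
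$$L(z)\ge c|\operatorname{Im}z|,\qquad \|\log r^+(z,\cdot)\|_{C^s(\mathbb T^2)}\le C_s|\operatorname{Im}z|^{-C_s}.\tag{2.3}$$

We use two elementary facts about holomorphic functions on a domain in $\mathbb C$.

**(A)** Suppose that $f_j$ is locally uniformly bounded and $|f_j|\le Ce^{-a_j}$ on a fixed disc, with $a_j\ge0$. Then $|f_j|\le Ce^{-ca_j}$ on each compact set. This is the two-constants theorem.

**(B)** A family satisfying a common bound $|f|\le C|\operatorname{Im}z|^{-C}$ on bounded sets is locally uniformly bounded. This follows from the area sub-mean inequality for $\log^+|f|$.

We also need the classical logarithm-free bound for quadratic Weyl sums [HL, FJK]. If $s$ is a continued fraction denominator of $\vartheta$, then for all real $\beta$,
$$\Big|\sum_{j=1}^ne(\vartheta j^2/2+\beta j)\Big|\le C(n/\sqrt s+\sqrt s).$$
Let $q$ be a continued fraction denominator of $\omega$, let $k\ne0$, and let $s$ be the largest denominator of $k\omega$ with $s\le2q$. Then $\|sk\omega\|<1/(2q)$, which forces $s|k|\ge q$. Hence
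$$\Big|\sum_{j=1}^ne(k\omega j^2/2+\beta j)\Big|\le C\sqrt{|k|q}\qquad(n\le3q).\tag{2.4}$$

## 3. There are no reflectionless intervals

In §§3–4, $\omega$ is any irrational number. For a nonempty open interval $J$, put $\mathcal D_J=(\mathbb C\setminus\mathbb R)\cup J$. Define $r=r^+$ for $\operatorname{Im}z>0$ and $r=r^-$ for $\operatorname{Im}z<0$.

**Proposition 3.** *There are no $p$ and $J$ such that $r(\cdot,p)$ extends holomorphically to $\mathcal D_J$.*

*Proof.* Suppose there are. By (2.2), the extension takes values in the lower half-plane. By (2.1), it exists along the forward orbit of $p$. By minimality and Montel's theorem, it exists for all $p$, and $r$ is continuous on $\mathcal D_J\times\mathbb T^2$. Fix $E_0\in J$ and a closed disc $\mathbb D\subset\mathcal D_J$ centered at $E_0$.

We first show that $r(E_0,\cdot)$ is real analytic, and then that this is impossible.

**Step 1. Approximate solutions for complex $y$.** Let $z$ lie in a fixed closed disc in the upper half-plane. Replacing $H_p^+$ by its restriction to $[0,n]$ changes $r^+$ by $O(e^{-cn})$. By a Neumann series, the resulting function is holomorphic and uniformly bounded for $|\operatorname{Im}x|\le c$, $|\operatorname{Im}y|\le c/n$. Thus, for every $n\geq 1$,
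$$|\hat r(z;k,l)|\le Ce^{-cn}+Ce^{-c|k|-c|l|/n}.$$
Taking $n\approx|k|+\sqrt{|l|}$ and using (A), we get
$$|\hat r(z;k,l)|\le Ce^{-c(|k|+\sqrt{|l|})}\tag{3.1}$$
for $z$ in a neighborhood of $\mathbb D$.

For small $\tau>0$, let $r_\tau$ be the part of the Fourier series with $|l|\le(c_1/\tau)^2$. Fix $c_1$ and $\epsilon$ small. On the set
$$z\in\mathbb D,\qquad|\operatorname{Im}x|\le4\epsilon,\qquad|\operatorname{Im}y|\le4\tau,$$
the derivatives of $r_\tau$ of each fixed order are bounded uniformly in $\tau$, and $r_\tau$ takes values in a fixed compact subset of the lower half-plane.

For real $x,y$ we have $r_\tau-r=O(e^{-c/\tau})$. By the three lines theorem, $r_\tau$ therefore solves (2.1) up to $O(e^{-c/\tau})$ for $|\operatorname{Im}x|\le2\epsilon$, $|\operatorname{Im}y|\le2\tau$. So does
$$\tilde r_\tau(z,x,y)=\overline{r_\tau(\bar z,\bar x,\bar y)}.$$
On this region,
$$(\mathsf B\circ T)^{-1}A\mathsf B=\operatorname{diag}(r_\tau,\tilde r_\tau)+O(e^{-c/\tau}),\qquad\mathsf B=\begin{pmatrix}r_\tau&\tilde r_\tau\\1&1\end{pmatrix}.\tag{3.2}$$
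Put $\varphi=\log\tilde r_\tau-\log r_\tau$, with principal logarithms. It is purely imaginary at real $(z,x,y)$, and its derivatives are bounded uniformly in $\tau$.

**Step 2. A linear equation.** Write $t=\operatorname{Im}y$. For small fixed $\beta>0$, consider the double wedge
$$\mathcal W=\{(z,y):\ |\operatorname{Re}z-E_0|<\beta,\ \ t\neq0,\ \ \beta<\operatorname{Im}z/t<2\beta\}.$$
Let $\mathcal W_\tau$ be its part with $\tau/2<|t|<\tau$. We use the Banach algebra of series $f=\sum_kf_k(z,y)e(kx)$, with $f_k$ holomorphic on $\mathcal W_\tau$ and $1$-periodic in $y$, under the norm
$$\|f\|=\sum_ke^{2\pi\epsilon|k|}\sup_{\mathcal W_\tau}|f_k|.$$
Equations involving composition with $T$ are understood on $|\operatorname{Im}x|<\epsilon/2$.

*Claim. The equation $s\circ T-e^\varphi s=f$ has a unique solution in this algebra, and $\|s\|\le e^{o(1/\tau)}\|f\|$ as $\tau\to0$.*

First we solve $\chi\circ T-\chi=\varphi-\varphi_0$. Set $\chi_0=0$ and
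$$\chi_ke(kx)=\begin{cases}-\sum_{j\ge0}(\varphi_ke(kx))\circ T^j,&kt>0,\\[2pt] \ \ \sum_{j<0}(\varphi_ke(kx))\circ T^j,&kt<0.\end{cases}$$
For real $x$, the $j$-th term is at most $e^{-2\pi|kjt|}\sup|\varphi_k|$. Hence $\tau\sup|\chi_k|\le Ce^{-4\pi\epsilon|k|}$.

Fix $k\ne0$ and $\delta>0$. As functions of $(x,\operatorname{Re}y)\in\mathbb T^2$, the functions $\varphi_ke(kx)$ form a bounded equicontinuous family with mean zero. By unique ergodicity, there is $N$ such that all their Birkhoff sums of length $N$ are at most $\delta N$. Group the series in blocks of length $N$. For small $\tau$, the $m$-th block is at most $2\delta Ne^{-2\pi|kt|mN}$. Thus $\tau\sup|\chi_k|\le C\delta$ for small $\tau$. Dominated convergence gives $\|\chi\|=o(1/\tau)$.

The substitution $s=e^\chi\sigma$ turns our equation into $\sigma\circ T-e^{\varphi_0}\sigma=\tilde f$, where $\tilde f=e^{\varphi_0-\varphi-\chi}f$. In Fourier modes,
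$$e\big(k(y+\omega/2)\big)\sigma_k(y+\omega)-e^{\varphi_0(y)}\sigma_k(y)=\tilde f_k(y).\tag{3.3}$$
This is a first order recursion whose multiplier has modulus $\exp(\operatorname{Re}\varphi_0+2\pi kt)$.

Write the mean of $\operatorname{Re}\varphi_0$ over $\operatorname{Re}y$ as $\mu t$. By Cauchy's theorem it can be computed at real $y$, so (2.2) gives
$$\mu t=2L(z)\operatorname{sgn}(\operatorname{Im}z)+O(e^{-c/\tau}).$$
This mean is also Lipschitz in $z$ and vanishes for real $z$. Together with (2.3), this gives $c\beta\le\mu\le C\beta$ for small $\tau$. Choose $\beta$ so that $\mu\le\pi$. Then $|\mu+2\pi k|\ge c$ for all $k$.

Both $\operatorname{Re}\varphi_0$ and $\operatorname{Re}\partial_y\varphi_0$ vanish at real points. So $t^{-1}\operatorname{Re}\varphi_0$ is uniformly bounded and uniformly Lipschitz in $\operatorname{Re}y$. Consequently, a product of $n$ consecutive multipliers has modulus
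$$\exp\big(tn(\mu+2\pi k+o(1))\big),$$
where the $o(1)$ term is bounded and tends to zero uniformly as $n\to\infty$.

Thus (3.3) is either expanding or contracting, at rate at least $c\tau$. In the expanding case, solve for $\sigma_k(y)$ and iterate. In the contracting case, solve for $\sigma_k(y+\omega)$ and iterate; here $kt\le0$, so the factor $e^{2\pi kt}$ on the source is at most one. In both cases we obtain a unique bounded solution. It is holomorphic, and $\sup|\sigma_k|\le C\tau^{-1}\sup|\tilde f_k|$. This proves the claim.

**Step 3. Exact solutions and analyticity.** Put $R=(r_\tau+s\tilde r_\tau)/(1+s)$. By (3.2), equation (2.1) for $R$ becomes
$$s\circ T-e^\varphi s=\mathcal N(s),$$
where $\mathcal N$ has norm and Lipschitz constant $O(e^{-c/\tau})$ on the unit ball. By the claim and the contraction principle, there is a unique solution in that ball. It gives an exact solution $R_\tau$ of (2.1) with $\|R_\tau-r_\tau\|=O(e^{-c/\tau})$.

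The same uniqueness argument applies on $\mathcal W_\tau\cap\mathcal W_{\tau'}$, where $r_\tau-r_{\tau'}$ has norm $O(e^{-c/\tau})$. Hence the $R_\tau$ agree on overlaps. For each real $x$, they define a holomorphic function on $\mathcal W\cap\{|t|<\tau_0\}$, bounded uniformly in $x$. From both halves of the wedge it has the continuous boundary value $r$.

Now apply the edge-of-the-wedge theorem [R]: a bounded function, holomorphic on two opposite wedges and continuous across their common real edge, extends with the same bound to a neighborhood of the edge that depends only on the wedges.

So $r(E_0,x,\cdot)$ is holomorphic and bounded in a strip, uniformly in real $x$. This gives $|\hat r(E_0;k,l)|\le Ce^{-c|l|}$. Together with (3.1), it shows that $r(E_0,\cdot)$ is real analytic on $\mathbb T^2$.

**Step 4. The contradiction.** Fix $z=E_0$. Let $Q(p)$ be the matrix with eigenvectors $(r,1)$, $(\bar r,1)$ and eigenvalues $1$, $-1$. It is holomorphic for $|\operatorname{Im}x|,|\operatorname{Im}y|<\delta$, for some $\delta>0$, and
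$$Q\circ T=AQA^{-1},\qquad Q^2=I,\qquad\operatorname{tr}Q=0.\tag{3.4}$$
The map $T$ shifts $\operatorname{Im}x$ by $\operatorname{Im}y$, and $A^{\pm1}$ is entire. Thus (3.4) continues $Q$ to all complex $x$ when $0<|\operatorname{Im}y|<\delta$. Shifting contours to $\operatorname{Im}y=\pm\delta/2$ and then to $\operatorname{Im}x=\pm Y$ gives, for every $Y$,
$$\|\hat Q(k,l)\|\le C_Ye^{-2\pi Y|k|-\pi\delta|l|}.$$
So $Q$ is entire in $x$ for real $y$ too, and (3.4) persists.

On the invariant tori $\{\operatorname{Im}x=\pm Y,\ y\text{ real}\}$, we have $\min|E_0-v|\to\infty$ as $Y\to\infty$. For large $Y$ the cocycle is therefore uniformly hyperbolic there, with stable and unstable directions tending to the coordinate axes. Since $Q$ is bounded on each torus and satisfies (3.4), it preserves both directions. Hence $Q=\pm\operatorname{diag}(1,-1)+o(1)$ as $Y\to\infty$.

By Liouville's theorem, $Q(\cdot,y)$ is constant and equals $\pm\operatorname{diag}(1,-1)$. This is impossible, because $(r,1)$ is an eigenvector and $r\ne0$. ∎

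## 4. The circle of even potentials

Let $G(n,j)$ be the kernel of $(H_p-z)^{-1}$, and write $g_n(z,p)=G(n,n)$. The xi function [GeS] is
$$\xi_p(E)=\tfrac1\pi\arg g_0(E+i0,p)\in[0,1].$$
It depends weakly continuously on $p$, and
$$\log g_0(z,p)-\log g_0(z,p')=\int\frac{\xi_p(E)-\xi_{p'}(E)}{E-z}\,dE.\tag{4.1}$$
Kotani's theorem [S] says that, for almost every $p$, $\xi_p=1/2$ almost everywhere on $\{L=0\}$. By weak continuity this holds for every $p$.

Write $\xi_x=\xi_{(x,0)}$ and define, up to a null set,
$$\mathcal K=\{E:\ x\mapsto\xi_x(E)\text{ is not almost everywhere constant}\}.$$
By Fubini's theorem and weak continuity, $\xi_x=\xi_{x'}$ almost everywhere outside $\mathcal K$, for all $x,x'$.

**Lemma 4.** *For real $E\notin\Sigma$, the number $g_0(E,(x,0))$ is nonzero and its sign is independent of $x$. Moreover, $\mathcal K\subset\Sigma\cap\{L>0\}$ up to a null set, and $|\mathcal K|\ge\max v-\min v$.*

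*Proof.* For $y=0$ the potential is even, so $\phi=(H_p-E)^{-1}\delta_0$ is even. If $\phi_0=0$, then $\operatorname{sgn}(n)\phi_n$ is an eigenvector with eigenvalue $E$, which is impossible. Continuity in $x$ gives the first assertion. Together with Kotani's theorem, it gives the second.

Comparing coefficients of $1/z$ in (4.1) yields
$$v(x)-v(x')=\int_{\mathcal K}(\xi_{x'}-\xi_x)\,dE\le|\mathcal K|.\qquad∎$$

Theorem 2 follows from Lemma 4 and the next proposition.

**Proposition 5.** *If an open interval $J$ meets $\Sigma$, then $|\mathcal K\cap J|>0$.*

*Proof.* Suppose $|\mathcal K\cap J|=0$.

**Step 1. A function with no jump across $J$.** By (4.1), the function
$$f(z,x)=\log g_0(z,(x,0))-\log g_0(z,(0,0))$$
is holomorphic on $\mathcal D_J$, and locally bounded uniformly in $x$. For $z$ in a closed disc in the upper half-plane, it is holomorphic in $x$ in a fixed strip. By (A), its Fourier coefficients decay exponentially on compact subsets of $\mathcal D_J$. Therefore
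$$h=\partial_xf=\partial_xg_0/g_0$$
is holomorphic on $\mathcal D_J$ for every $x$.

**Step 2. An identity.** Let $p=(x,0)$ and $\dot V_j=\partial_xV_j$. Normalize $\psi^\pm_0=1$. Then $\psi_j^-=\psi^+_{-j}$, and $G(n,j)=g_0\psi_n^+\psi_j^-$ for $j\le n$.

The expression
$$P(n,j)=g_0(\psi_n^+\psi_j^--\psi_n^-\psi_j^+)$$
is a polynomial in $z$: as a function of $n$, it is the solution with values $0,1$ at $j,j+1$. Likewise $\psi_n^++\psi_n^-$ is a polynomial, being the solution with values $2,\ z-V_0$ at $0,1$.

Let $\sum'$ denote a sum whose end terms have weight $1/2$. For $n\ge1$ put
$$S_n=\sideset{}{'}\sum_{0\le j\le n}\dot V_jg_j,\qquad\Phi_n=\sum_{j\in\mathbb Z}\operatorname{sgn}(j-n)\dot V_jG(n,j)^2.$$
The resolvent identity gives $\partial_xg_0=-\sum_j\dot V_jG(0,j)^2$. Since $\dot V$ is even,
$$\sideset{}{'}\sum_{j\ge0}\dot V_j(\psi_j^+)^2=\sideset{}{'}\sum_{j\le0}\dot V_j(\psi_j^-)^2=-\frac h{2g_0}.\tag{4.2}$$
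Next,
$$P(n,j)^2=g_0^2(\psi^+_n)^2(\psi_j^-)^2+g_0^2(\psi_n^-)^2(\psi_j^+)^2-2g_ng_j.$$
Multiply by $\dot V_j$ and apply $\sum'_{0\le j\le n}$. Write this sum as $\sum'_{j\le n}-\sum'_{j\le0}$ in the first term, and as $\sum'_{j\ge0}-\sum'_{j\ge n}$ in the second. Using (4.2), we get
$$F_n:=2g_nS_n+\Phi_n=\frac h2P(n,0)(\psi_n^++\psi_n^-)-\sideset{}{'}\sum_{0\le j\le n}\dot V_jP(n,j)^2.$$
Hence $F_n$ is holomorphic on $\mathcal D_J$. Note also that $|\Phi_n|\le C|\operatorname{Im}z|^{-2}$.

**Step 3. The size of $S_n$.** Let $q$ be a large continued fraction denominator of $\omega$. The quotient $G(0,j)G(j,n)/G(0,n)$ equals $g_j$ for $0\le j\le n$. It equals $G(0,j)^2/g_0$ for $j<0$, and $G(n,j)^2/g_n$ for $j>n$. Since $\sum_j|G(n,j)|^2=\operatorname{Im}g_n/\operatorname{Im}z$, it follows that
$$\partial_x\log G(0,n)=-S_n+O(|\operatorname{Im}z|^{-1}).$$
Also $G(0,n)=g_0\prod_{j=1}^nr^+(z,T^jp)$. Therefore
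$$S_n=-\sum_{j=1}^n(\partial_x\log r^+)(z,T^jp)+O(|\operatorname{Im}z|^{-1}).$$
The function $\partial_x\log r^+$ has only Fourier modes $(k,l)$ with $k\neq0$. By (2.3) and (2.4), for bounded $z$ and all $x$,
$$|S_n|+|F_n|\le C\sqrt q\,|\operatorname{Im}z|^{-C}\qquad(n\le3q).\tag{4.3}$$

For a lower bound, fix $k\ge1$ with $\hat v(k)\ne0$. Put $N=\lfloor q/(100k)\rfloor$ and
$$W_n=\sum_{0\le j<n}e(k\omega j^2/2),\qquad\Theta(y)=\sum_{0\le j<N}e(k\omega j^2/2+kjy).$$
By Parseval's identity, $\max|\Theta|\ge\sqrt N$. The points $m\omega$, $0\le m<q$, are $2/q$-dense. By Bernstein's inequality, one of them satisfies
$$|W_{m+N}-W_m|=|\Theta(m\omega)|\ge\sqrt N/2.$$
So $|W_n|\ge c\sqrt q$ for some $n=n_q\le2q$.

The $k$-th Fourier coefficient in $x$ of $\sum_{0\le j<n}\dot V_j$ is $2\pi ik\hat v(k)W_n$. We can therefore choose $x=x_q$ with
$$\Big|\sideset{}{'}\sum_{0\le j\le n}\dot V_j\Big|\ge c\sqrt q.\tag{4.4}$$

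**Step 4. Passing to the limit.** By (4.3) and (B), along a subsequence of $q$'s, $S_{n_q}/\sqrt q$ converges locally uniformly on $\mathbb C\setminus\Sigma$ to a holomorphic function $D$. Since $g_j\sim-1/z$ at infinity, integrating over a large circle and using (4.4) shows that $D\not\equiv0$.

We may assume that $T^{n_q}(x_q,0)\to p^*$. For $j=-1,0,1$ and nonreal $z$,
$$F_{n_q+j}(z)/\sqrt q\to2D(z)g_j(z,p^*).$$
By (4.3) and (B), these three limits extend holomorphically to $\mathcal D_J$. Thus, at $p^*$, the ratios $g_{\pm1}/g_0$ are meromorphic on $\mathcal D_J$. By conjugation symmetry they are real on $J$.

Put $\rho^\pm=r^\pm(z,Tp^*)$. At $p^*$ we have
$$\rho^+\rho^-=\frac{g_1}{g_0},\qquad(z-V_0-\rho^+)(z-V_0-\rho^-)=\frac{g_{-1}}{g_0},\qquad\rho^+-\rho^-=\frac1{g_0}.$$
So $\rho^\pm$ are the roots of a monic quadratic whose coefficients are meromorphic on $\mathcal D_J$ and real on $J$. Its discriminant is $g_0^{-2}\not\equiv0$.

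Suppose the discriminant is nowhere negative on $J$. Then $g_0$ and $g_1$ have continuous real boundary values off a discrete subset of $J$. Since $\{\delta_0,\delta_1\}$ is cyclic, $\Sigma\cap J$ is discrete. This is impossible, because $\Sigma$ has no isolated points.

Hence the discriminant is negative on a subinterval free of poles. There
$$\rho^+(E+i0)=\overline{\rho^-(E+i0)}=\rho^-(E-i0),$$
and the boundary values are continuous. By Morera's theorem, this contradicts Proposition 3. ∎

## 5. Large deviations whenever $L>0$

From now on $\omega$ is Diophantine and $E$ is real. Put $u_n=\frac1n\log\|M_n\|$.

**Proposition 6.** *There is $a>0$ with the following property. Every $E_0$ with $L(E_0)>0$ has a neighborhood on which, uniformly for all large $n$ and for every $y$,*
$$\sup_xu_n(x,y)\le L(E)+n^{-a},\qquad\big|\{x:u_n(x,y)<L(E)-n^{-a}\}\big|\le e^{-n^a}.$$
*Moreover, $L$ is continuous.*

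We start at large $\operatorname{Im}x$, where the cocycle is uniformly hyperbolic, and descend to the real axis. The descent is possible because its step lengths form a divergent harmonic series.

### Tools

We use two standard properties of semialgebraic sets in a fixed number of variables; see [B3, Chapter 9]. First, a formula with a bounded number of quantifiers, built from sets of degree at most $M$, defines a set of degree at most $M^C$. Second, a set of degree $M\geq 2$ meets each line in at most $M^C$ components.

If $\mathcal S\subset[0,1]^2$ has degree $M$, its boundary meets at most $M^C/\rho$ squares of a grid of mesh $\rho$. Hence a finite point set of discrepancy $\delta$ satisfies
$$\big|\text{fraction of the points in }\mathcal S-|\mathcal S|\big|\le M^C\delta^{1/3}.\tag{5.1}$$
By the Weyl and Erdős–Turán–Koksma inequalities, every orbit segment of $T$ of length $n$ has discrepancy $O(n^{-c})$. The same holds for the points $(j\omega,j/n)$, $0\le j<n$.

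We also use the avalanche principle [GS]. Let $A_1,\dots,A_k\in SL_2(\mathbb C)$ satisfy $\|A_j\|\ge\mu>k$, with $\mu$ large, and $\|A_{j+1}A_j\|>\mu^{-1/2}\|A_{j+1}\|\|A_j\|$. Then
$$\log\|A_k\cdots A_1\|=\sum_{j=1}^{k-1}\log\|A_{j+1}A_j\|-\sum_{j=2}^{k-1}\log\|A_j\|+O(k/\mu).\tag{5.2}$$

Restrict $E$ to a bounded open interval, and fix $\gamma>0$. Choose $Y>0$ so that $|E-v(x+iY)|\ge10$ for all real $x$ and these $E$. Constants below are uniform in $E$ and in the height $\epsilon\in[0,Y]$. Define
$$\bar u_n(y,\epsilon)=\int u_n(x+i\epsilon,y)\,dx,\qquad L_n(\epsilon)=\int\bar u_n(y,\epsilon)\,dy,$$
$$\ell_n(\epsilon)=\inf_y\bar u_n(y,\epsilon),\qquad U_n(\epsilon)=\sup_{x,y}u_n(x+i\epsilon,y).$$
The function $u_n$ is subharmonic in $x$, and $0\le u_n\le C$ for $|\operatorname{Im}x|\le Y+2$. Thus $L_n$ and $U_n$ are convex, and uniformly Lipschitz for $|\epsilon|\le Y+1$. They are even, so $L_n(\epsilon)\ge L_n(0)$. Also $u_n\circ T-u_n=O(1/n)$.

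**Lemma 7.** *There is an integer $b\ge2$ such that, for large $m$ and $n\ge m^b$, uniformly in $x,y$,*
$$\frac1n\sum_{j<n}u_m\big(T^j(x+i\epsilon,y)\big)=L_m(\epsilon)+O(1/m),\qquad U_n(\epsilon)\le L_m(\epsilon)+C/m.$$

*Proof.* On $[0,1]^2$, approximate the squared Hilbert–Schmidt norm of $M_m$ within $1$ by a Taylor polynomial of degree $m^C$. Using this polynomial in place of $\|M_m\|^2$ changes $u_m$ by $O(1/m)$. Apply (5.1) to its superlevel sets and integrate over the level. This gives the first assertion. The second follows from the subadditive inequality $u_n\le\frac1n\sum_{j<n}u_m\circ T^j+Cm/n$. ∎

**Lemma 8.** *Let $0<\tau<1/10$, and suppose $\Lambda-\tau^2\le\ell_n(\epsilon)\le U_n(\epsilon)\le\Lambda+\tau^2$. Then for all $y$, all $\eta>0$ and $|\epsilon'-\epsilon|\le\tau$,*
$$\big|\{x:|u_n(x+i\epsilon',y)-\Lambda|>\eta\}\big|\le Ce^{-c\eta/\tau}.$$

*Proof.* At height $\epsilon$, the nonnegative function $\Lambda+\tau^2-u_n$ has integral at most $2\tau^2$. So each arc of length $\tau$ contains a point $x_0$ with $u_n(x_0+i\epsilon,y)\ge\Lambda-2\tau$.

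Since $U_n$ is Lipschitz, for a suitable constant $C_1$ the subharmonic function
$$w(\zeta)=\tau^{-1}\big(u_n(x_0+i\epsilon+\tau\zeta,y)-\Lambda\big)-C_1$$
is nonpositive on $|\zeta|<8$, and $w(0)\ge-C$. By the Riesz representation, on $|\zeta|<2$ it is the sum of a bounded function and a logarithmic potential of bounded mass. Jensen's inequality then gives $\int e^{-cw}\le C$ along any segment in that disc. Apply Chebyshev's inequality and sum over $O(1/\tau)$ arcs. ∎

### The descent

Put $B=8b^3$, and consider the condition
$$(\ast)_{N,\epsilon}:\qquad U_N(\epsilon)-\ell_{2N}(\epsilon)\le(\log N)^{-4}.$$

**Lemma 9.** *There is $c_0>0$ with the following property. Let $N$ be a sufficiently large power of two, and assume $(\ast)_{N,\epsilon}$ and $L_N(\epsilon)\ge\gamma$. Put $\Lambda=2L_{2N}(\epsilon)-L_N(\epsilon)$.*

*(i) We have $|\Lambda-L_N(\epsilon)|\le2(\log N)^{-4}$, and for $N^{2b}\le n\le N^B$,*
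$$\Lambda-C/N\le\ell_n(\epsilon)\le U_n(\epsilon)\le\Lambda+C/N.$$

*(ii) The condition $(\ast)_{N',\epsilon'}$ holds for $N'=N^{4b^2}$ and all $\epsilon'\in[0,Y]$ with $|\epsilon'-\epsilon|\le c_0/\log\log N$.*

*Proof.* (i) We omit $\epsilon$. The first inequality follows from $\ell_{2N}\le L_{2N}\le L_N\le U_N$.

Subadditivity gives $U_{2N}\le U_N$ and $\ell_N\ge2\ell_{2N}-U_N$. Apply Lemma 8 with $\tau=2(\log N)^{-2}$. For every $y$, both $u_N$ and $u_{2N}$ lie within $\gamma/100$ of $U_N\ge\gamma$, outside a set of $x$ of measure $Ce^{-c\log^2N}$.

For $N^2\le n\le N^B$ and $k=\lfloor n/N\rfloor$, we can therefore apply (5.2) to $k$ blocks of length $N$, with $\mu=e^{\gamma N/4}$, outside a set of measure $1/N$. Integrating in $x$ gives
$$\bar u_n(y)=\frac1k\sum_{j<k}(2\bar u_{2N}-\bar u_N)(y+jN\omega)+O(1/N).$$
Averaging over $y,y+\omega,\dots,y+(N-1)\omega$ gives
$$\bar u_n(y)=\frac1n\sum_{j<n}(2\bar u_{2N}-\bar u_N)(y+j\omega)+O(1/N).$$
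In particular $L_{N^2}=\Lambda+O(1/N)$. For $n\ge N^{2b}$, Lemma 7 with $m=N,2N$ gives the bound on $\ell_n$. With $m=N^2$, it gives the bound on $U_n$.

(ii) Apply Lemma 8 to (i), with $\tau=c_0/\log\log N$. If $c_0$ is small, then for $N^{2b}\le n\le N^B$ and every $y$,
$$\big|\{x:|u_n(x+i\epsilon',y)-\Lambda|>\gamma/100\}\big|\le\kappa:=(\log N)^{-6}.$$
Work at height $\epsilon'$, and put
$$\Delta_n=\sup_y\Big[\tfrac12\bar u_n(y)+\tfrac12\bar u_n(y+n\omega)-\bar u_{2n}(y)\Big].$$
Let $N^{2b}\le n\le N'$. Outside a set of measure $7\kappa$, (5.2) applies to four consecutive blocks of length $n$ and reads
$$\log\frac{\|A_4A_3\|\,\|A_2A_1\|}{\|A_4A_3A_2A_1\|}=\log\frac{\|A_3\|\,\|A_2\|}{\|A_3A_2\|}+O(e^{-\gamma n/4}).$$
Integration gives $\Delta_{2n}\le\frac12\Delta_n+C\kappa$. Hence $\Delta_n\le C\kappa$ for all powers of two between $m=N^{4b}$ and $N'=m^b$. Summing over these $O(\log N)$ scales gives
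$$\bar u_{2N'}(y)\ge\frac m{2N'}\sum_{j<2N'/m}\bar u_m(y+jm\omega)-C\kappa\log N.$$
Average over $m$ consecutive shifts of $y$ and use Lemma 7. We obtain
$$\ell_{2N'}\ge L_m-C/m-C(\log N)^{-5},\qquad U_{N'}\le L_m+C/m.$$
This proves (ii) for large $N$. ∎

*Proof of Proposition 6.* At height $Y$, the upper left entry of every $M_n$ is at least nine times each other entry in modulus. It follows that $\Delta_n\le C/n$ there. The last part of the preceding proof gives $(\ast)_{N_0,Y}$ for arbitrarily large powers of two $N_0$. Fix a large one, and set
$$\epsilon_0=Y,\qquad N_{j+1}=N_j^{4b^2},\qquad\epsilon_{j+1}=\max\Big(0,\ \epsilon_j-\frac{c_0}{\log\log N_j}\Big).$$
Since $\log\log N_j$ grows linearly in $j$, we have $\epsilon_{j_0}=0$ for some $j_0$ independent of $E$.

Let $\mathcal U$ be the open set of energies in our interval at which $L_{N_{j_0}}(0)>2\gamma$. It contains all those with $L(E)>2\gamma$. Take $E\in\mathcal U$. For $j\le j_0$,
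$$L_{N_j}(\epsilon_j)\ge L_{N_j}(0)\ge L_{N_{j_0}}(0)>2\gamma.$$
So Lemma 9 applies successively and gives $(\ast)_{N_{j_0},0}$.

At each later step, $L_{N_j}(0)$ decreases by at most $3(\log N_j)^{-4}$. These losses sum to less than $\gamma$ when $N_0$ is large. Hence the induction continues indefinitely at height zero.

The ranges $[N_j^{2b},N_j^B]$, $j\ge j_0$, share endpoints and cover all large integers. Therefore the corresponding constants $\Lambda_j$ satisfy $|\Lambda_{j+1}-\Lambda_j|\le C/N_j$, and so $|\Lambda_j-L(E)|\le C/N_j$. Thus, uniformly on $\mathcal U$,
$$L(E)-Cn^{-1/B}\le\ell_n(0)\le U_n(0)\le L(E)+Cn^{-1/B}.$$
Lemma 8 with $\tau=Cn^{-1/(2B)}$ gives the stated estimates with $a=1/(5B)$.

On $\mathcal U$, $L$ is a uniform limit of continuous functions. As $\gamma$ is arbitrary, $L$ is continuous wherever it is positive. At its zeros it is continuous by upper semicontinuity. ∎

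## 6. Localization

We prove Theorem 1(3). Fix $x$. The set $\{L>0\}$ is covered by the interiors of countably many compact intervals $I$ on which Proposition 6 holds uniformly and $0.99\gamma\le L\le1.01\gamma$, for some $\gamma=\gamma(I)>0$. Fix such an $I$.

Spectral measures are carried by the energies that admit a nonzero polynomially bounded solution. So it suffices to show that, for almost every $y$, every such solution $\psi$ with energy $E\in\operatorname{int}I$ decays exponentially.

Call a site $k$ *$n$-regular* if $u_{2n}(T^{k-n}p)\ge0.9\gamma$. Up to sign, the entries of $M_{2n}(E,T^{k-n}p)$ are the determinants of $H_p-E$ on $[k-n,k+n-1]$, with endpoints possibly removed. Also $\|M_j\|\le Ce^{1.1\gamma j}$. By Cramer's rule, for large $n$ every $n$-regular site satisfies
$$|\psi_k|\le e^{-\gamma n/2}\max_{|j-k|\le n+1}|\psi_j|.\tag{6.1}$$

**Step 1. $E$ is close to a finite-volume eigenvalue.** Put $J_n=(2n^2)^b$. By Lemma 7, the average of $u_{2n^2}$ over any orbit segment of length $J_n$ is $L(E)+o(1)$. Each term is at most $L(E)+o(1)$. Hence all but a fraction $o(1)$ of any $J_n$ consecutive sites are $n^2$-regular.

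So there is $j\in[J_n,2J_n)$ such that both $j$ and $-j$ are $n^2$-regular. By (6.1), the restriction of $\psi$ to $(-j,j)$ is an approximate eigenvector. For large $n$,
$$\operatorname{dist}\big(E,\operatorname{spec}H_p|_{(-j,j)}\big)\le e^{-\gamma n^2/4}.\tag{6.2}$$

**Step 2. The resonant set.** For $|j|\le2J_n$, approximate $V_j$ on $[0,1]^2$ within $e^{-n^2}$ by a real polynomial of degree $n^C$. Mark the resulting matrices with a tilde.

Let $\mathcal S\subset[0,1)^3$ consist of the triples $(y,x',y')$ for which there are $j\le2J_n$ and an eigenvalue $E'\in I$ of $\tilde H_{(x,y)}|_{(-j,j)}$ with
$$\|\tilde M_{2n}(E',(x',y'))\|_{HS}\le e^{1.9\gamma n}.$$
This set is semialgebraic of degree at most $n^C$. For fixed $y$ there are at most $n^C$ possible values of $E'$. By Proposition 6, for every $(y,y')$ the $x'$-section of $\mathcal S$ has measure at most $\eta=e^{-n^a}$.

The next lemma is a variant of the elimination lemmas in [BGS, B3].

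**Lemma 10.** *Fix an integer $\nu$ sufficiently large, and put $K=n^\nu$. For large $n$,*
$$\big|\{y:\ (y,T^k(x,y))\in\mathcal S\text{ for some }K\le|k|\le5K\}\big|\le n^{-2}.$$

*Proof.* The exponents $C,c$ below do not depend on $\nu$. For $\beta\in\mathbb T$, put
$$\mathcal S_\beta=\{(y,x'):\ (y,x',y+\beta\bmod1)\in\mathcal S\}.$$
Let $Y_k$ be the set of $y$ with $(y,T^k(x,y))\in\mathcal S$. It is the projection of the intersection of $\mathcal S_{k\omega}$ with the line
$$x'=x+ky+k^2\omega/2\pmod1.$$

For fixed $x'$, the $y$-section of $\mathcal S_{k\omega}$ has at most $n^C$ components. So it contains at most $|k|\cdot|\text{section}|+n^C$ points of a progression with step $1/|k|$. Integrating in $x'$ and dividing by $|k|$ gives
$$|Y_k|\le\eta+n^C/K.\tag{6.3}$$

Call $(\beta,s)$ *exceptional* if $\mathcal S_\beta$ contains a segment of slope $s$ whose projection to the $y$-axis has length $K^{-3}$. Our line consists of $O(K)$ segments, each meeting $\mathcal S_{k\omega}$ in at most $n^C$ components. Hence, if $(k\omega,k)$ is not exceptional,
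$$|Y_k|\le n^CK^{-2}.\tag{6.4}$$

Fix $\beta$, and suppose there are $K^4$ exceptional slopes that are pairwise at least $\sqrt\eta$ apart. Choose a segment for each. Two of these segments are within vertical distance $\eta$ only over a set of $y$ of measure at most $2\sqrt\eta$. Outside the union of these sets, different segments lie in different components of the vertical section, so at most $n^C$ of them lie over $y$. Summing the lengths of the projections gives
$$K\le n^C+K^{12}\sqrt\eta,$$
which is false for large $\nu$ and $n$. Therefore the exceptional slopes have measure at most $2K^4\sqrt\eta$.

The set of pairs $(\beta,s/K)$ with $(\beta,s)$ exceptional and $|s|\le5K$ is thus semialgebraic of degree $n^C$, and its measure is smaller than any power of $1/K$. By (5.1), at most $n^CK^{1-c}$ of the pairs $(k\omega,k)$ are exceptional.

Use (6.3) for these $k$ and (6.4) for the others. We get $\sum_k|Y_k|\le n^CK^{-c}\le n^{-2}$. ∎

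**Step 3. Decay.** By the Borel–Cantelli lemma, almost every $y$ lies outside the set in Lemma 10 for all large $n$. Fix such a $y$.

By (6.2), some eigenvalue $E'$ in the definition of $\mathcal S$ satisfies $|E-E'|\le e^{-cn^2}$. Then $\|M_{2n}(E,\cdot)-\tilde M_{2n}(E',\cdot)\|\le1$. Consequently, every site with $K+n\le|k|\le5K-n$ is $n$-regular.

Iterating (6.1) $\lfloor K/(2n)\rfloor$ times and using the polynomial bound on $\psi$ gives
$$|\psi_k|\le e^{-\gamma K/5}\qquad(2K\le|k|\le4K).$$
As $n$ varies, these ranges cover all large $|k|$. This proves Theorem 1(3). ∎

## 7. Intervals in the spectrum

**Lemma 11.** *Almost every point of $\mathcal K$ lies in the interior of $\Sigma$.*

*Proof.* Proposition 6 holds for every $y$, so we may apply it at $y=0$. Let $L(E)>0$. For almost every $x$, we have $u_n(x,0)\to L(E)$. By Ruelle's theorem [DF], the most contracted directions $s_n(E,x)$ of $M_n$ converge to the initial direction $s(E,x)$ of a solution that decays exponentially at $+\infty$.

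The angle between $s_n$ and $s_{n+1}$ is at most $C\|M_n\|^{-2}$. By Proposition 6, $s_n\to s$ in measure in $x$, locally uniformly in $E$. Each $s_n$ is continuous where $\|M_n\|>1$. Hence $E\mapsto s(E,\cdot)$ is continuous in measure on $\{L>0\}$.

Whenever a solution $\psi$ at a real energy is square summable at $+\infty$, we have $r^+(E+i0)=\psi_0/\psi_{-1}$ in $\mathbb R\cup\{\infty\}$. For $y=0$, symmetry gives
$$1/g_0=z-v(x)-2/r^+.$$
So, for every $E$ with $L(E)>0$, the boundary value
$$\Gamma(E,x)=g_0(E+i0,(x,0))\in\mathbb R\cup\{\infty\}$$
exists for almost every $x$, and $E\mapsto\Gamma(E,\cdot)$ is continuous in measure.

Boundary values of nonconstant Herglotz functions are finite and nonzero almost everywhere. By Lemma 4 and Fubini's theorem, for almost every $E\in\mathcal K$ we therefore have $L(E)>0$ and $\Gamma(E,x)\notin\{0,\infty\}$ for almost every $x$.

For such $E$, the definition of $\mathcal K$ says that $\Gamma(E,\cdot)$ takes each sign on a set of positive measure. The same is then true at all nearby energies. By Lemma 4, all these energies belong to $\Sigma$. ∎

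*Proof of Theorem 1.* Part (1) is contained in Proposition 6, and part (3) was proved in §6. Lemmas 4 and 11 give $\mathcal K\subset\mathcal O$ up to a null set. Part (2) follows from Lemma 4 and Proposition 5.

For the phases in (3), the spectrum is pure point on the open set $\mathcal O\subset\Sigma$. The eigenvalues are therefore dense in $\mathcal O$, and hence in $\Sigma$. The assertion for $|\lambda|>1$ follows from (3) and Herman's bound. ∎
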